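\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\ot}{\otimes}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\cR}{\check R}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Unitary representations of Yangians and Kirillov--Reshetikhin crystals]{Unitary representations of Yangians and quantum loop algebras, and Kirillov--Reshetikhin crystals}
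\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-dimensional unitary representations of the Yangian and of the quantum loop algebra of any simple Lie algebra. The irreducible ones are the tensor products of centred Kirillov--Reshetikhin modules and of their complementary series. As an application, we prove that every Kirillov--Reshetikhin module of every untwisted quantum affine algebra has a crystal pseudobase, and that its crystal is simple. Conversely, every module with a simple crystal is a tensor product of Kirillov--Reshetikhin modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Drinfeld introduced the Yangian $Y(\g)$ of a simple Lie algebra $\g$ as a source of rational solutions of the quantum Yang--Baxter equation \cite{Dr}. Any two finite-dimensional irreducible modules determine an $R$-matrix. This statement, and the equivalence of the $J$ and current presentations of $Y(\g)$, are proved in \cite{GRW}. To describe a scattering process, or a spin chain with a self-adjoint Hamiltonian, an $R$-matrix should be unitary. This happens when the modules are unitary for the compact real form of $Y(\g)$. The real form is read off from the $J$-presentation, while the irreducible modules are classified by Drinfeld polynomials, which belong to the current presentation. In this paper we determine which Drinfeld polynomials give unitary modules, both for $Y(\g)$ and for the quantum loop algebra $U_q(L\g)$ with $0<q<1$.

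The answer involves the Kirillov--Reshetikhin (KR) modules $W_{i,m}(a)$, whose Drinfeld roots form a single string of length $m$ and step $d_i$, centred at $a$. The irreducible unitary modules are exactly the tensor products of modules of the form
\[
W_{i,m}(a)\ \text{ with }\re a=0,\qquad\qquad W_{i,m}(a)\ot W_{i,m}(-\bar a)\ \text{ with }0<\re a<d_i/2 .
\]
This is Theorem \ref{T:dual}, the first of our three main results.

The other two concern the limit $q\to0$. Hatayama, Kuniba, Okado, Takagi and Yamada conjectured that every KR module has a crystal base \cite{HKOTY}. For $m=1$ this is a theorem of Kashiwara \cite{Ka}. For general $m$, the known results provide a crystal pseudobase, that is, a crystal base up to signs, which suffices to define the crystal. They cover the nonexceptional types \cite{KMN,OS}, the types $G_2^{(1)}$ and $D_4^{(3)}$ \cite{Nao}, and the multiplicity-free and near adjoint nodes of the other types \cite{BS,NS}. All of them use a criterion from \cite{KMN}, which requires norm estimates for an explicit family of vectors, one for each $\g$-isotypic summand counted with multiplicity. As far as we know, the conjecture has remained open for some nodes of $E_7^{(1)}$, $E_8^{(1)}$, $F_4^{(1)}$ and $E_6^{(2)}$, including the trivalent nodes of $E_7$ and $E_8$.

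In Theorem \ref{T:KR} we construct a crystal pseudobase for every KR module of every untwisted type, and show that the crystal is simple. The proof is uniform and does not use the decomposition into $\g$-modules. In Theorem \ref{T:conv} we prove a converse: a module with a simple crystal is a tensor product of KR modules. This applies in particular to the good modules of \cite{Ka}, for which the statement is a conjecture usually attributed to Kashiwara. We do not treat twisted types, the removal of the signs, or the perfectness of the crystals.

Several ideas are borrowed. The plan of the classification is that of Tadi\'c's classification of the unitary dual of $p$-adic $GL_n$ \cite{Ta}, with KR modules in place of Speh representations. As in the version of that argument due to Lapid and M\'inguez \cite{LM}, the irreducibility of tensor products comes from the method of Kang, Kashiwara, Kim and Oh \cite{KKKO}. The passage from an integral positive definite form to a signed basis goes back to \cite{KMN}, and simple crystals were introduced in \cite{AK}. There are two new points. First, the $T$-system describes the end of the complementary series, so it carries unitarity along strings and across the Dynkin diagram. Second, the $R$-matrix of a unitary module with itself forces the limit at $q=0$ to be connected, and this replaces the norm estimates.

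Section \ref{sec:prelim} recalls the results on finite-dimensional modules that we use and derives three lemmas from them. Unitary modules are classified in Section \ref{sec:unit}, and crystals are the subject of Section \ref{sec:crys}. One module of type $E_8$ needs a separate computation, which is carried out in the Appendix.

\section{Yangians and quantum loop algebras}\label{sec:prelim}

\subsection{Compact real forms}

Let $\g$ be a complex simple Lie algebra with simple roots $\alpha_i$ $(i\in I)$, highest root $\vartheta$ and Weyl group $\mcW$. We normalize the invariant form $(\cdot,\cdot)$ so that short roots have square length $2$. Set $\hat I=I\sqcup\{0\}$, $\alpha_0=-\vartheta$, $d_i=(\alpha_i,\alpha_i)/2$ and $c_{ij}=(\alpha_i,\alpha_j)/d_i$. Let $X\mapsto X^*$ be the antilinear anti-involution of $\g$ which exchanges the positive and negative Chevalley generators.

The Yangian $Y=Y(\g)$ is generated by the elements $X$ and $J(X)$, for $X\in\g$, subject to Drinfeld's relations \cite[Definition 2.1]{GRW} with $\hbar=1$. The elements of $\g$ are primitive, and
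\[
\Delta(J(X))=J(X)\ot1+1\ot J(X)+\hf[X\ot1,\Omega].
\]
The quantum loop algebra $U=U_q(L\g)$ is the untwisted quantum affine algebra at level zero, with Drinfeld--Jimbo generators $e_i,f_i,t_i^{\pm1}$ $(i\in\hat I)$. We set $q_i=q^{d_i}$ and use the coproduct
\[
\Delta(e_i)=e_i\ot t_i^{-1}+1\ot e_i,\qquad \Delta(f_i)=f_i\ot1+t_i\ot f_i,\qquad \Delta(t_i)=t_i\ot t_i .
\]
Until Section \ref{sec:crys}, $q$ is a real number with $0<q<1$, and $\mcA$ denotes either $Y$ or $U$. All modules are finite-dimensional, and $U$-modules are of type 1. The formulas
\begin{equation}\label{star}
J(X)^*=-J(X^*),\qquad\qquad e_i^*=q_i^{-1}t_i^{-1}f_i,\quad f_i^*=q_i^{-1}t_ie_i,\quad t_i^*=t_i
\end{equation}
preserve the defining relations. They define an antilinear anti-involution of $\mcA$ satisfying $\Delta\circ *=(*\ot*)\circ\Delta$.

\begin{definition}
A form $\langle\cdot,\cdot\rangle$ on an $\mcA$-module is \emph{invariant} if $\langle yu,w\rangle=\langle u,y^*w\rangle$ for all $y\in\mcA$. A module is \emph{Hermitian} if it has a non-degenerate invariant Hermitian form, and \emph{unitary} if it has a positive definite one.
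\end{definition}

Our Hermitian forms are antilinear in the first variable. Unitary modules are semisimple, and a tensor product of unitary modules is unitary.

\subsection{Finite-dimensional representations}

Set $\bbA=\C$ for $Y$. For $U$, set $\bbA=\C/\frac{\pi\sqrt{-1}}{\log q}\Z$, so that $a\in\bbA$ stands for the usual spectral parameter $q^{2a}$. Complex conjugation and real parts are defined on $\bbA$.

The irreducible modules $L(P)$ are indexed by the finite multisets $P$ in $I\times\bbA$. The elements of $P$ are the roots of the Drinfeld polynomials, and we call them the \emph{roots} of $L(P)$. For $Y$, we use the symmetric convention in which the highest weight at the node $i$ is $\prod_{(i,a)\in P}\frac{u-a+d_i/2}{u-a-d_i/2}$. Unions of multisets are written additively.

We write $V(b)$ for the twist of a module $V$ which translates all roots by $b$. For $Y$ it is given by $J(X)\mapsto J(X)+bX$. For $U$ it is given by $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$, with $z=q^{\pm 2b}$; the sign depends on conventions and plays no role, and we take it to be $+$. Set
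\[
P_{i,m}(a)=\{(i,\,a+(m+1-2k)d_i/2):1\le k\le m\},\qquad W_{i,m}(a)=L(P_{i,m}(a)),\qquad V_i(a)=W_{i,1}(a).
\]
The $W_{i,m}(a)$ with $m\ge1$ are the KR modules, and $W_{i,0}(a)=\C$. Introduce variables $Y_{i,a}$, and set
\[
Y^P=\prod_{(i,a)\in P}Y_{i,a},\qquad A_{j,b}=Y_{j,b+d_j/2}\,Y_{j,b-d_j/2}\prod_{l\ne j}\big(Y^{P_{l,-c_{lj}}(b)}\big)^{-1}.
\]
Two parameters are \emph{congruent} if their difference lies in $\hf\Z$. Congruent parameters are ordered from left to right by their real parts. We collect the known results that we need.

\begin{proposition}\label{P:known}
\begin{enumerate}
\item[(i)] The Grothendieck ring $K$ of $\mcA$ is the polynomial ring over $\Z$ in the classes $[V_i(a)]$. The $q$-character $\chi$ is a ring homomorphism from $K$ to $\Z[Y_{i,a}^{\pm1}]$. Moreover, $\chi(L(P))$ is the sum of $Y^P$ and of monomials $Y^P\prod A_{j,b}^{-1}$, where the product is non-empty and each $b$ is congruent to a root of $P$.
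\item[(ii)] If no root of $P$ is congruent to a root of $Q$, then $L(P)\ot L(Q)\cong L(P+Q)$.
\item[(iii)] For $L(P)=W_{i,m}(a)$, each product in \textup{(i)} contains the factor $A^{-1}_{i,a+md_i/2}$.
\item[(iv)] For $m\ge1$ we have the $T$-system
\begin{equation}\label{T}
[W_{i,m}(a+d_i/2)]\,[W_{i,m}(a-d_i/2)]=[W_{i,m+1}(a)\ot W_{i,m-1}(a)]+[S_{i,m}(a)],
\end{equation}
and both modules on the right-hand side are irreducible. Each root $(j,b)$ of $S_{i,m}(a)$ has $j\ne i$, and $b$ is congruent to $a$ and strictly to the left of $a+md_i/2$. Finally, $S_{i,1}(a)=\bigotimes_{j\ne i}W_{j,-c_{ji}}(a)$.
\end{enumerate}
\end{proposition}

For $U$, part (i) is proved in \cite{FR,FM}, part (ii) in \cite{Ch,FM}, and parts (iii) and (iv) in \cite{Na1,He}. These are statements about $K$, so the choice among the usual coproducts is immaterial.

For $Y$ they follow from the work of Gautam and Toledano Laredo \cite{GTL}. Consider a horizontal strip in $\C$ on which $a\mapsto q^{2a}$ is injective. Then the $Y$-modules whose composition factors have their roots in the strip are equivalent to the corresponding $U$-modules. The equivalence preserves weights, Drinfeld roots and $q$-characters, and the $q$-character of $Y$ is multiplicative by \cite{Kn}. Any finite set of roots lies in such a strip when $q$ is close to $1$.

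We also use Kashiwara's fundamental modules $W(\varpi_i)$, which are defined over $\Q(q)$; see \cite{Ka,Na2} and \cite[Section 3]{OS}. Each has a $\Z[q^{\pm1}]$-form, stable under the generators $e_j,f_j,t_j^{\pm1}$, whose highest weight space is generated by a vector $v$. This form carries a $\Z[q^{\pm1}]$-valued invariant symmetric bilinear form with $\langle v,v\rangle=1$.

\subsection{Three lemmas on tensor products}

The following observation from \cite{FM} is immediate from the formula for $A_{j,b}$:
\begin{equation}\label{right}
\parbox{0.85\textwidth}{in a non-empty product of factors $A_{j,b}^{-1}$ with congruent parameters $b$, the rightmost variables have negative exponents, and their position is the largest of the $b+d_j/2$.}
\end{equation}

\begin{lemma}\label{L:close}
Suppose that $|a_p-a_l|<d_i$ whenever $a_p$ and $a_l$ are congruent. Then $W_{i,m}(a_1)\ot\cdots\ot W_{i,m}(a_k)$ is irreducible.
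\end{lemma}

\begin{proof}
By Proposition \ref{P:known}(ii), we may assume that all the $a_p$ are congruent. Let $P$ be the union of the strings. By part (iii), any monomial of the $q$-character other than $Y^P$ is $Y^P$ times a product of factors $A_{j,b}^{-1}$ containing some $A^{-1}_{i,a_p+md_i/2}$. By \eqref{right}, this product has a negative exponent at or beyond $a_p+(m+1)d_i/2$. That position is strictly to the right of all the roots of $P$. Hence $Y^P$ is the only monomial without negative exponents, and there is only one composition factor.
\end{proof}

\begin{lemma}\label{L:prime}
The class of a KR module is a prime element of $K$.
\end{lemma}

\begin{proof}
Suppose that the roots of $P$ lie in $c-\hf\Z_{\ge0}$, and let $L(Q)\ne L(P)$ be a composition factor of $\bigotimes_{(j,b)\in P}V_j(b)$. Then $Y^Q=Y^P\prod A_{j,b}^{-1}$. The rightmost variables of the product must be cancelled by $Y^P$, so the roots of $Q$ also lie in $c-\hf\Z_{\ge0}$. By induction on the highest weight, $[L(P)]$ is a polynomial in the $[V_j(b)]$ with $b\in c-\hf\Z_{\ge0}$. It is the sum of $\prod_{(j,b)\in P}[V_j(b)]$ and of monomials of lower weight.

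Write $d=d_i$ and $w_m(a)=[W_{i,m}(a)]$. We claim that, with $x=[V_i(a+md/2)]$,
\begin{equation}\label{lin}
w_m(a+d/2)=x\,w_{m-1}(a)+(\text{terms not involving }x).
\end{equation}
This is clear for $m=1$. By the previous paragraph, $x$ does not occur in $w_{m-1}(a)$, $w_m(a-d/2)$ or $[S_{i,m}(a)]$. Therefore \eqref{T} and \eqref{lin} give $w_{m+1}(a)=x\,w_m(a-d/2)+(\text{terms not involving }x)$. This is the claim for $m+1$, with $a$ replaced by $a-d/2$.

We now argue by induction on $m$, the case $m=1$ being clear. If $m\ge2$ and $w_m(a+d/2)$ is reducible, then by \eqref{lin} it has a non-unit factor which divides $w_{m-1}(a)$. As $w_{m-1}(a)$ is prime, it divides $w_m(a+d/2)$, and hence $[S_{i,m}(a)]$ by \eqref{T}. But the top weight term of $w_{m-1}(a)$ is a non-constant monomial in variables attached to $i$, and that of $[S_{i,m}(a)]$ is a monomial in variables attached to other nodes. This is a contradiction.
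\end{proof}

The next lemma is a weak form of the main theorem of \cite{KKKO}. We include a proof which applies to both algebras.

\begin{lemma}\label{L:real}
Let $V$ and $W$ be irreducible, and suppose that $V\ot V$ is irreducible. If $V\ot W$ is semisimple, then it is irreducible.
\end{lemma}

\begin{proof}
For generic $a$ we have $V(a)\ot W\cong W\ot V(a)$, by Proposition \ref{P:known}(ii). The intertwining equations are linear, so they have a non-zero solution $\cR_{VW}(a)$ which is rational in $a$ for $Y$, and in $q^{2a}$ for $U$. (For $Y$, see also \cite[Theorem 3.10]{GRW}.) After rescaling, it is regular at $a=0$ with value $r\ne0$. In the same way we obtain $\cR_{VV}(a)$. Since $V\ot V$ is irreducible, we may assume that $\cR_{VV}(0)=1$.

Let $X$ be an isotypic component of $V\ot W$ with $r(X)\ne0$. For generic $a$, the subspaces $V(a)\ot X$ and $X\ot V(a)$ are isotypic components of the same type, again by Proposition \ref{P:known}(ii). Hence the intertwiner
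\[
(1\ot\cR_{VW}(a))(\cR_{VV}(a)\ot1):V(a)\ot V\ot W\longrightarrow V\ot W\ot V(a)
\]
maps the first into the second. At $a=0$ this gives $V\ot r(X)\subset X\ot V$. Applying a suitable linear form to the last factor, we find $w\ne0$ in $W$ with $V\ot w\subset X$.

The vectors $w$ with this property form a submodule. Indeed, they form the kernel of the homomorphism $W\to V'\ot\big((V\ot W)/X\big)$ adjoint to the projection, where $V'$ is the appropriate dual of $V$. Thus $X=V\ot W$. As the highest weight space of $V\ot W$ is a line, $X$ is irreducible.
\end{proof}

\section{Unitary representations}\label{sec:unit}

In this section we show that the KR modules and their complementary series are unitary, and then that they generate all unitary modules.

\subsection{Hermitian modules}

Let $V^\dagger$ be the conjugate dual space of $V$, with $\mcA$ acting through $*$. This operation is exact and preserves weights. It satisfies $(V\ot W)^\dagger=V^\dagger\ot W^\dagger$ and $V(b)^\dagger=V^\dagger(-\bar b)$.

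An irreducible module $V$ is Hermitian exactly when $V\cong V^\dagger$. In that case, by Schur's Lemma, it has a unique invariant sesquilinear form taking the value $1$ on a given highest weight vector, and this form is Hermitian.

\begin{lemma}\label{L:norm}
After translating all roots by a common constant, we have $L(P)^\dagger\cong L(P^\dagger)$, where $P^\dagger$ is obtained from $P$ by $(i,a)\mapsto(i,-\bar a)$.
\end{lemma}

\begin{proof}
There are constants $\gamma_i\in\bbA$ with $V_i(a)^\dagger\cong V_i(\gamma_i-\bar a)$. Since $L(P)$ is the composition factor of highest weight in a tensor product of fundamental modules, $\dagger$ acts on the roots of any $L(P)$ by the same rule. Applying $\dagger$ to \eqref{T} with $m=1$ and $a=0$ gives $S_{i,1}(0)^\dagger\cong S_{i,1}(\gamma_i)$. Hence $\gamma_j=\gamma_i$ for adjacent nodes, and all the $\gamma_i$ are equal.

It remains to find one Hermitian fundamental module, whose root we then take as the origin. For $Y$, twist $V_i(a)$ so that $J(h_i)$ kills the highest weight vector, where $h_i$ is the $i$-th simple coroot. This property determines the twist, and it is preserved by $\dagger$. For $U$, specialize $W(\varpi_i)$ and take the quotient of $Uv$ by the radical of the form.
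\end{proof}

We use this normalization from now on. If $V$ is unitary and $\re b=0$, then $V(b)$ is unitary for the same form. Part (ii) of the next lemma is the finite-dimensional case of a classical principle on the ends of complementary series \cite{Mi}.

\begin{lemma}\label{L:ends}
\begin{enumerate}
\item[(i)] Let $V$ and $W$ be Hermitian. If $V\ot W$ is irreducible and unitary, then $V$ and $W$ are unitary.
\item[(ii)] Let $\rho_x$, for $0\le x\le x_1$, be a continuous family of representations of $\mcA$ on one vector space, all with the same weight decomposition. Suppose that $\rho_0$ is unitary, and that $\rho_x$ is irreducible and Hermitian for $x<x_1$. Then $\rho_x$ is unitary for $x<x_1$, and every composition factor of $\rho_{x_1}$ is unitary.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the product of the two forms is invariant. By Schur's Lemma it is definite, so both forms are definite.

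In (ii), let $x<x_1$. The normalized invariant form of $\rho_x$ is the unique solution of a linear system depending continuously on $x$, so it is continuous in $x$. It is non-degenerate for all $x<x_1$ and positive at $x=0$, hence positive throughout.

Choosing orthonormal bases, we obtain matrix $*$-representations $\rho'_x\cong\rho_x$. For $y\in\mcA$, the square of the Hilbert--Schmidt norm of $\rho'_x(y)$ is $\operatorname{tr}\rho_x(y^*y)$, which stays bounded as $x\to x_1$. Since $\mcA$ is finitely generated, the $\rho'_x$ converge along a subsequence to a $*$-representation. The limit has the same trace function as $\rho_{x_1}$, and therefore the same composition factors.
\end{proof}

\subsection{Unitarity of Kirillov--Reshetikhin modules}

\begin{definition}
The \emph{basic} modules are the $W_{i,m}(a)$ with $\re a=0$, and the modules
\[
C_{i,m}(a)=W_{i,m}(a)\ot W_{i,m}(-\bar a)\quad\text{with }0<\re a<d_i/2 .
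\]
Here $i\in I$ and $m\ge1$.
\end{definition}

By Lemma \ref{L:close}, a basic module and its tensor square are irreducible. By Lemma \ref{L:norm}, a basic module is Hermitian.

\begin{theorem}\label{T:basic}
Every basic module is unitary.
\end{theorem}

\begin{proof}
\textit{Step 1}: If $W_{i,m}(0)$ is unitary, then so are $W_{i,m+1}(0)$, $S_{i,m}(0)$ and all the basic modules $C_{i,m}(a)$.

Consider the family $W_{i,m}(x)\ot W_{i,m}(-x)$ for $0\le x\le d_i/2$. For $x<d_i/2$ it is irreducible and Hermitian, by Lemmas \ref{L:close} and \ref{L:norm}. At $x=0$ it is unitary. By Lemma \ref{L:ends}(ii), it is unitary for all $x<d_i/2$. Twisting by imaginary parameters gives all the $C_{i,m}(a)$.

By \eqref{T}, the composition factors at $x=d_i/2$ are $W_{i,m+1}(0)\ot W_{i,m-1}(0)$ and $S_{i,m}(0)$. Both are unitary by Lemma \ref{L:ends}(ii). Lemma \ref{L:ends}(i) then shows that $W_{i,m+1}(0)$ is unitary.

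\medskip
\noindent\textit{Step 2}: There is a short simple root $\alpha_{i_0}$ such that $V_{i_0}(0)$ is unitary.

Here all roots count as short if $\g$ is simply laced. Suppose that $\g$ is not of type $E_8$. Then there is a short node whose fundamental $Y$-module is irreducible over $\g$, by \cite[Theorem 7]{Dr} or \cite[Proposition 12.1.17]{CP}; see also \cite[Proposition 3.4]{GRW}. One may take a minuscule node, the node of the $26$-dimensional module of $F_4$, or that of the $7$-dimensional module of $G_2$. The corresponding $U$-module has the same weights, so it is irreducible over $U_q(\g)$.

An invariant Hermitian form on an irreducible module over $\g$ or $U_q(\g)$ is definite. Thus the Hermitian module $V_{i_0}(0)$ is unitary. Type $E_8$ is treated in Appendix \ref{app}.

\medskip
\noindent\textit{Step 3}: Conclusion.

Suppose that $V_i(0)$ is unitary, and let $j$ be adjacent to $i$ with $d_j\ge d_i$. Then $c_{ji}=-1$, so $V_j(0)$ is a tensor factor of $S_{i,1}(0)$, and the other factors are Hermitian. By Step 1 and Lemma \ref{L:ends}(i), $V_j(0)$ is unitary. Every node is reached from $i_0$ by a path along which $d_j$ does not decrease, so all the $V_j(0)$ are unitary. The theorem now follows from Step 1 by induction on $m$.
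\end{proof}

\subsection{The classification}

\begin{lemma}\label{L:gen}
If $P=P^\dagger$, then $P+P_1=P_2$, where $P_1$ and $P_2$ are sums of root multisets of basic modules. If the roots of $P$ are rational numbers, then these basic modules can be chosen with rational parameters.
\end{lemma}

\begin{proof}
A root $(i,a)$ with $\re a=0$ is the root of the basic module $V_i(a)$. It remains to express a pair $\{(i,a),(i,-\bar a)\}$ with $t=\re a>0$ as an integer combination of root multisets of basic modules. Write $t=x+(m-1)d_i/2$ with $0\le x<d_i/2$ and $m\ge1$. Consider $W_{i,m}(a-t)$ if $x=0$, and $C_{i,m}(a-t+x)$ if $x>0$. Its roots consist of the given pair and of a $\dagger$-invariant multiset whose real parts are smaller than $(m-1)d_i/2$ in absolute value. We conclude by induction on $m$.
\end{proof}

\begin{theorem}\label{T:dual}
Let $\mcA$ be $Y(\g)$, or $U_q(L\g)$ with $0<q<1$. Every tensor product of basic modules is irreducible and unitary. Conversely, every finite-dimensional irreducible unitary $\mcA$-module is isomorphic to a tensor product of basic modules, and the factors are unique up to order.
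\end{theorem}

\begin{proof}
Let $V$ be basic, and let $M$ be irreducible and unitary. By Theorem \ref{T:basic}, $V\ot M$ is unitary, hence semisimple. By Lemma \ref{L:real}, it is irreducible. Repeating this, we see that $T\ot M$ is irreducible and unitary for every tensor product $T$ of basic modules. The case $M=\C$ is the first assertion.

Now let $M=L(P)$ be unitary, so that $P=P^\dagger$. By Lemma \ref{L:gen}, there are tensor products $T_1$ and $T_2$ of basic modules such that the irreducible modules $T_1\ot M$ and $T_2$ have the same roots. Hence
\[
[T_1]\,[M]=[T_2]
\]
in the unique factorization domain $K$. By Lemma \ref{L:prime}, the KR factors of $T_1$ occur among those of $T_2$, and $[M]$ is the product of the remaining ones.

The remaining factors are modules $W_{i,m}(a)$ with $|\re a|<d_i/2$. Their multiset is invariant under $a\mapsto-\bar a$, as this holds for $T_1$ and $T_2$. They can therefore be grouped into basic modules, whose tensor product is $M$. Uniqueness also follows from Lemma \ref{L:prime}.
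\end{proof}

\begin{remark}
Let $V$ and $W$ be irreducible and unitary, and normalize $\cR_{VW}(a)$ on the highest weight vectors. For $\re a=0$ it is an isomorphism between irreducible unitary modules, and hence a unitary operator. In particular, for the Yangian, the local Hamiltonian $\cR_{VV}'(0)$ is self-adjoint.
\end{remark}

\section{An application to crystal bases}\label{sec:crys}

In this section $q$ is an indeterminate. Modules are defined over $\Bbbk=\Q(q^{1/N})$ for some $N\ge1$, and $A\subset\Bbbk$ is the local ring at $q=0$. Let $\F$ be the field of complex Puiseux series in $q$, with valuation ring $\mcO$ and maximal ideal $\m$. We write $M_\F=M\ot_\Bbbk\F$.

For any transcendental number $q_0\in(0,1)$ there is a field isomorphism $\F\cong\C$ sending $q^{1/n}$ to $q_0^{1/n}$ for all $n$. The results of Section \ref{sec:prelim} therefore hold over $\F$. We now write roots multiplicatively, as elements $q^{2a}$ of $\F^\times$. For $z\in\F^\times$, we denote by $M_z$ the twist of $M_\F$ by $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$.

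Let $M^\sharp$ be the dual space of $M$, with $U$ acting through the \emph{linear} anti-involution given by \eqref{star}. As in Lemma \ref{L:norm}, we may normalize the roots so that $\sharp$ inverts them. Since $W(\varpi_i)^\sharp\cong W(\varpi_i)$, the root of $W(\varpi_i)$ is then $\pm1$.

\subsection{Simple crystals}

Fix $i\in\hat I$. A module is spanned by vectors $f_i^{(k)}u$, where $u$ is a weight vector with $e_iu=0$. The Kashiwara operators are defined on the non-zero vectors of this form by $\tf_if_i^{(k)}u=f_i^{(k+1)}u$ and $\te_if_i^{(k)}u=f_i^{(k-1)}u$, where $f_i^{(-1)}=0$.

\begin{definition}[\cite{KMN}]
A \emph{crystal pseudobase} of $M$ is a pair $(L_0,B)$ with the following properties.
\begin{itemize}
\item $L_0$ is an $A$-lattice in $M$, graded by weights and stable under all the $\te_i$ and $\tf_i$.
\item $B=B'\sqcup(-B')$, where $B'$ is a $\Q$-basis of $L_0/q^{1/N}L_0$ consisting of weight vectors.
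\item The $\te_i$ and $\tf_i$ map $B$ to $B\sqcup\{0\}$, and for $b,b'\in B$ we have $b'=\tf_ib$ if and only if $b=\te_ib'$.
\end{itemize}
Its \emph{crystal} is $B/\{\pm1\}$.
\end{definition}

Let $H$ be the reduction at $q=0$ of a lattice which is graded by weights and stable under the Kashiwara operators. Let $h\in H$ have weight $\nu$, and put $n=\nu(\alpha_i^\vee)$. Set $S_ih=\tf_i^{\,n}h$ if $n\ge0$, and $S_ih=\te_i^{\,-n}h$ if $n\le0$. Say that $h$ is \emph{$i$-extremal} if $n\ge0$ and $\te_ih=0$, or if $n\le0$ and $\tf_ih=0$. It is \emph{extremal} if all the vectors $S_{i_l}\cdots S_{i_1}h$ are $i$-extremal for all $i\in\hat I$.

If $n\ge0$, then $\nu+\alpha_i$ is longer than $\nu$, and similarly for $n\le0$. Consequently:
\begin{equation}\label{max}
\parbox{0.85\textwidth}{if $H'\ne0$ is a weight-graded subspace of $H$ stable under the $\te_i$ and $\tf_i$, then the vectors of $H'$ whose weight has maximal length are extremal.}
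\end{equation}
A crystal is \emph{simple} if, for some weight $\lambda$, exactly one element has weight $\lambda$ and every extremal element has its weight in $\mcW\lambda$. Simple crystals are connected, and a tensor product of simple crystals is simple \cite{AK,Ka}.

\subsection{Existence of Kirillov--Reshetikhin crystals}

Let $\Bbbk_\Z$ be the ring of fractions $f/g$ with $f\in\Z[q^{\pm1/N}]$ and $g\in1+q^{1/N}\Z[q^{1/N}]$. All the quantum integers $[n]_{q_i}$ with $n\ge1$ are units in $\Bbbk_\Z$. Let $U_\Z$ be the $\Bbbk_\Z$-algebra generated by the $e_i$, $f_i$ and $t_i^{\pm1}$.

\begin{proposition}\label{P:crit}
Let $M$ be a module over $\Bbbk$ such that $M_\F$ is irreducible, with highest weight $\lambda$ and highest weight vector $v\in M$. Assume the following.
\begin{enumerate}
\item[(a)] $M$ has an invariant symmetric bilinear form with $\langle v,v\rangle=1$, such that the leading coefficient of $\langle u,u\rangle$ at $q=0$ is positive for every $u\ne0$.
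\item[(b)] The form takes values in $\Bbbk_\Z$ on $M_\Z=U_\Z v$.
\item[(c)] $M_z\ot M_\F$ is irreducible for every $z\in\mcO^\times$.
\end{enumerate}
Then $M$ has a crystal pseudobase, and its crystal is simple.
\end{proposition}

\begin{proof}
\textit{Step 1}: The Hilbert space at $q=0$.

Extend the form to $M_\F$, so that it is Hermitian for the complex conjugation of coefficients. By (a), $M_\F$ has orthonormal bases. Each of them spans over $\mcO$ the lattice
\[
L=\{u\in M_\F:\langle u,u\rangle\in\mcO\}.
\]
Thus $H=L/\m L$ is a complex Hilbert space of dimension $\dim M$.

Fix $i\in\hat I$. Then $M_\F$ is an orthogonal sum of irreducible modules for the $i$-th copy of $U_{q_i}(\mathfrak{sl}_2)$, each generated by a unit weight vector $u$ with $e_iu=0$. If $u$ has weight $n$ for this copy, then \eqref{star} gives
\begin{equation}\label{norms}
\langle f_i^{(k)}u,f_i^{(k)}u\rangle=q_i^{k(n-k)}\begin{bmatrix}n\\k\end{bmatrix}_{q_i}\in1+\m\qquad(0\le k\le n).
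\end{equation}
So the vectors $f_i^{(k)}u$ form a basis of $L$ whose image in $H$ is orthonormal. Hence $\te_i$ and $\tf_i$ preserve $L$, and they act on $H$ as mutually adjoint partial isometries.

Let $c\in\C$ with $|c|=1$. The form is also invariant on $M_c$. The same discussion therefore applies to $M_c\ot M_\F$ and $M_\F\ot M_c$, with the lattice $L\ot L$ and the Hilbert space $H\ot H$.

\medskip
\noindent\textit{Step 2}: The $R$-matrix at $q=0$ is a Laurent polynomial.

For $z\in\mcO^\times$, the module $M_z\ot M_\F$ is irreducible by (c). It is isomorphic to $M_\F\ot M_z$, since $K$ is commutative. Hence there is an intertwiner $\cR(z):M_z\ot M_\F\to M_\F\ot M_z$ which is rational in $z$ and fixes $v\ot v$.

It has no pole in $\mcO^\times$, because the leading coefficient at such a pole would be a non-zero homomorphism killing $v\ot v$. Moreover, $\cR(1)=1$ by Schur's Lemma. It follows that $D(z)\cR(z)$ is a Laurent polynomial, for some product $D(z)$ of factors $1-\eta z^{\pm1}$ with $\eta\in\m$.

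For $c\in\C$ with $|c|=1$, the map $\cR(c)$ is an isometry, since an invariant Hermitian form on an irreducible module is determined by its value on the highest weight vector. So $D(c)\cR(c)$ preserves $L\ot L$ for all such $c$. By interpolation, every coefficient of $D(z)\cR(z)$ preserves $L\ot L$. Reducing modulo $\m$, we obtain
\[
r(z)\in\operatorname{End}(H\ot H)[z^{\pm1}],\qquad r(1)=1 .
\]
For $|c|=1$, the operator $r(c)$ is the reduction of $\cR(c)$. It intertwines the Kashiwara operators of $M_c\ot M_\F$ with those of $M_\F\ot M_c$.

\medskip
\noindent\textit{Step 3}: Every non-zero extremal vector of $H$ has its weight in $\mcW\lambda$.

Let $E_\nu$ be the space of extremal vectors of weight $\nu$. The operator $S_i$ maps $E_\nu$ isometrically onto $E_{s_i\nu}$, where $s_0$ acts as the reflection $s_\vartheta$. By \eqref{max}, $E_\lambda=\C v$. Suppose that $E_\mu\ne0$ for some dominant weight $\mu\ne\lambda$.

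The long roots span the weight space, so there is a long root $\beta$ with $\lambda(\beta^\vee)\ne\mu(\beta^\vee)$. Choose $w\in\mcW$ with $w\beta=\vartheta$. Let $S$ be the product of operators $S_i$ which first follows a word in $I$ for $w$, then applies $S_0$, and finally follows a word in $I$ for $w^{-1}s_\vartheta$. Then $S$ preserves weights, and it acts unitarily on $E_\lambda$ and $E_\mu$. Choose $h\ne0$ in $E_\mu$ with $Sh=\sigma h$, and write $Sv=\sigma'v$. Set $y=v\ot h\in H\ot H$.

We compute the action of $S$ on $y$. Let $u,u'$ be vectors killed by $e_i$, of weights $n,n'\ge0$ for the $i$-th copy of $U_{q_i}(\mathfrak{sl}_2)$. Then
\[
e_i(u\ot u')=0\qquad\text{and}\qquad f_i^{(n+n')}(u\ot u')=f_i^{(n)}u\ot f_i^{(n')}u',
\]
and the same holds with $e_i$ and $f_i$ exchanged. By Step 1, an $i$-extremal vector of $H$ lifts to a vector of $L$ killed by $e_i$ or $f_i$, according to the sign of its weight. Since $\lambda$ and $\mu$ are both dominant, $(w'\lambda)(\alpha_i^\vee)$ and $(w'\mu)(\alpha_i^\vee)$ never have opposite signs, for any $w'\in\mcW$ and $i\in\hat I$. Hence $S$ acts on $y$ factor by factor.

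Twisting a factor by $c$ affects only the step $S_0$. If that factor starts with weight $\nu$, it has weight $w\nu$ at this step, and $(w\nu)(\alpha_0^\vee)=-\nu(\beta^\vee)$. So the twist multiplies the result by $c^{\nu(\beta^\vee)}$. Denote by $S'$ and $S''$ the operators $S$ on the weight space $(H\ot H)_{\lambda+\mu}$ for the modules $M_c\ot M_\F$ and $M_\F\ot M_c$, respectively. We have shown that
\[
S'y=c^{\lambda(\beta^\vee)}\sigma\sigma'\,y,\qquad S''y=c^{\mu(\beta^\vee)}\sigma\sigma'\,y .
\]
The operator $S''$ is a product of partial isometries, so it has norm at most $1$. Its eigenvalue on $y$ has modulus $1$. Therefore $y$ is also an eigenvector of the adjoint of $S''$, with the conjugate eigenvalue.

Put $g(z)=\langle y,r(z)y\rangle\in\C[z^{\pm1}]$. Pairing the equality $r(c)S'y=S''r(c)y$ with $y$, we obtain
\[
\big(c^{\lambda(\beta^\vee)}-c^{\mu(\beta^\vee)}\big)\,g(c)=0\qquad\text{whenever }|c|=1 .
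\]
Hence $g=0$. But $g(1)=\langle y,y\rangle\ne0$, a contradiction.

\medskip
\noindent\textit{Step 4}: Construction of the basis.

The Kashiwara operators preserve $M_\Z$. Indeed, let $u=\sum_{k\le l}f_i^{(k)}u_k$ be a weight vector of $M_\Z$, with $e_iu_k=0$ and $f_i^{(l)}u_l\neq0$. Then $e_i^{(l)}u$ is the product of $u_l$ and a unit of $\Bbbk_\Z$. By descending induction, all the $u_k$ lie in $M_\Z$.

Let $H_\Z$ be the image of $M_\Z\cap L$ in $H$. It is a subgroup stable under the $\te_i$ and $\tf_i$. By (b), the inner product takes integer values on it. Let $B$ be the set of weight vectors of norm $1$ in $H_\Z$. By the Cauchy--Schwarz inequality, two elements of $B$ are equal, opposite or orthogonal.

For $b\in B$, the squared norm of $\tf_ib$ is an integer which is at most $1$. So either $\tf_ib=0$ or $\tf_ib\in B$. In the latter case $\te_i\tf_ib=b$, because $\tf_i$ is a partial isometry with adjoint $\te_i$. The same holds with $\te_i$ and $\tf_i$ exchanged.

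The orthogonal complement $H'$ of $B$ is graded by weights and stable under the Kashiwara operators. If $H'\ne0$, then by \eqref{max} and Step 3 it contains a non-zero extremal vector with weight in $\mcW\lambda$. It then contains $v$, which is impossible since $v\in B$. Thus $B$ spans $H$.

Lift one element of each pair $\pm b$ to a weight vector in $M_\Z\cap L$. These lifts form an $\mcO$-basis of $L$, so their $A$-span is $L_0=L\cap M$. Hence $(L_0,B)$ is a crystal pseudobase. Its crystal is simple by Step 3.
\end{proof}

Let $\mathbf y$ be a finite multiset of rational numbers. Denote by $M_i(\mathbf y)$ the irreducible subquotient of $\bigotimes_{y\in\mathbf y}W(\varpi_i)_{q^y}$ which contains the product of the highest weight vectors. It is defined over $\Bbbk$ for a suitable $N$, and it remains irreducible over $\F$. For $\mathbf y_m=\{(m+1-2k)d_i:1\le k\le m\}$, it is the KR module $W^{i,m}$ over $\Q(q)$ given by the fusion construction of \cite{KMN,OS}. For rational $x$ with $0<x<d_i$, we also set
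\[
C^{i,m}_x=M_i\big((\mathbf y_m+x)\cup(\mathbf y_m-x)\big).
\]

\begin{theorem}\label{T:KR}
For every simple Lie algebra $\g$, every $i\in I$ and every $m\ge1$, the KR module $W^{i,m}$ has a crystal pseudobase over $\Q(q)$, and its crystal is simple. The same holds for the modules $C^{i,m}_x$ over $\Bbbk$.
\end{theorem}

\begin{proof}
Let $M$ be one of these modules. We check the hypotheses of Proposition \ref{P:crit}. The roots of $M$ are invariant under inversion, so $M\cong M^\sharp$. Hence $M$ has an invariant bilinear form with $\langle v,v\rangle=1$, which is symmetric by uniqueness.

The elements of weight zero of $U_\Z$ act on $v$ by scalars in $\Bbbk_\Z$, because this holds in the tensor product of the integral forms of the $W(\varpi_i)_{q^y}$. As $U_\Z$ is stable under the anti-involution \eqref{star}, this gives (b).

Specialize $q$ to a transcendental number $q_0\in(0,1)$. The module $W(\varpi_i)$ becomes Hermitian, so it becomes $V_i(a)$ with $\re a=0$. Then $M$ becomes the basic module $W_{i,m}(a)$ or $C_{i,m}(a+x/2)$. By Theorem \ref{T:basic}, the specialized form is positive definite. Thus, for $u\ne0$, the function $\langle u,u\rangle$ is positive at every such $q_0$. This gives (a).

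Finally, let $z\in\mcO^\times$. The module $M_z\ot M_\F$ is a tensor product of KR modules of type $(i,m)$. Up to a common sign, their parameters are $z$ and $1$, or $zq^{\pm x}$ and $q^{\pm x}$. If the ratio of two of these is an integer power of $q$, then its exponent is smaller than $2d_i$ in absolute value, since $z$ has valuation zero. Lemma \ref{L:close} now gives (c).
\end{proof}

\subsection{Modules with a simple crystal}

The following lemma is a variant, with spectral parameters, of an argument from \cite{AK}.

\begin{lemma}\label{L:tens}
Suppose that $M^1,\dots,M^k$ have crystal pseudobases with simple crystals, and let $z_1,\dots,z_k\in\mcO^\times$. Then $T=M^1_{z_1}\ot\cdots\ot M^k_{z_k}$ is irreducible.
\end{lemma}

\begin{proof}
Let $L$ be the tensor product of the lattices, extended to $\mcO$, and let $H=L/\m L$. The space $H$ is a direct sum of lines indexed by the tensor product $B$ of the crystals. Twisting by a unit only rescales the vectors of each $0$-string by units. By Kashiwara's tensor product rule, the $\te_i$ and $\tf_i$ therefore preserve $L$, and they permute these lines as they do the elements of $B$. The crystal $B$ is simple.

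Let $T'\ne0$ be a submodule, and let $H'$ be the image of $T'\cap L$ in $H$. Then $\dim H'=\dim T'$. By \eqref{max}, $H'$ contains a non-zero extremal vector $h$. The Kashiwara operators never send two distinct lines to the same line, so every element of $B$ occurring in $h$ is extremal. As $B$ is simple, $h$ spans one of the lines. As $B$ is connected, $H'=H$.
\end{proof}

\begin{theorem}\label{T:conv}
Let $M$ be a finite-dimensional module over $\Bbbk$ having a crystal pseudobase with a simple crystal. Then $M_\F$ is isomorphic to a tensor product of KR modules.
\end{theorem}

\begin{proof}
By Lemma \ref{L:tens}, $M_\F$ is irreducible, say $M_\F=L(P)$. The dual lattice and the dual basis form a crystal pseudobase of $M^\sharp$ with the same crystal. This can be checked for each $i$ on the irreducible $U_{q_i}(\mathfrak{sl}_2)$-modules, where it follows from \eqref{norms}.

Each root of $P$ can be written uniquely as $cq^y$ with $c\in\mcO^\times$ and $y\in\Q$. Grouping the roots according to $c$ and applying Proposition \ref{P:known}(ii), we obtain
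\[
M_\F\cong\bigotimes_cL(P_c)_c ,
\]
where the roots of each $P_c$ lie in $q^{\Q}$. It suffices to prove the theorem for one factor $V=L(P_c)$.

The roots of $V\ot V^\sharp$ lie in $q^\Q$ and are invariant under inversion. By Lemma \ref{L:gen}, there are modules $T_1$ and $T_2$ such that $V\ot V^\sharp\ot T_1$ and $T_2$ have the same multiset of roots. Each of them is a tensor product of modules $W^{i,m}$ and $C^{i,m}_x$, twisted by signs.

By Theorem \ref{T:KR} and Lemma \ref{L:tens}, both $T_2$ and $M_{c^{-1}}\ot(M^\sharp)_c\ot T_1$ are irreducible. Up to reordering, $V\ot V^\sharp\ot T_1$ is a tensor factor of the latter, so it is irreducible as well. Therefore
\[
[V]\,[V^\sharp]\,[T_1]=[T_2].
\]
By Lemma \ref{L:prime}, $[V]$ is a product of classes of KR modules. Since $V$ is irreducible, it is isomorphic to their tensor product.
\end{proof}

\appendix

\section{Step 2 of the proof of Theorem \ref{T:basic} in type $E_8$}\label{app}

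Let $\g$ be of type $E_8$, and let $V$ be a fundamental module whose highest weight is $\vartheta$. By \cite[Theorem 8]{Dr}, $V$ is the sum of the adjoint and trivial representations of $\g$, or of $U_q(\g)$. It suffices to show that some twist of $V$ is unitary, because such a twist has a purely imaginary root.

\medskip
\noindent\textit{Step 1}: The Yangian.

Write $V=\g\oplus\C\mathbf 1$. Since $V$ is irreducible and $J$ is $\g$-equivariant, we may rescale $\mathbf 1$ and twist $V$ so that
\[
J(X)\mathbf 1=X,\qquad J(X)Z=b\,(X,Z)\,\mathbf 1\qquad(X,Z\in\g)
\]
for some $b\in\C$. If $b$ is real and negative, then the formulas
\[
\langle X,Z\rangle=(X^*,Z),\qquad \langle X,\mathbf 1\rangle=0,\qquad \langle\mathbf 1,\mathbf 1\rangle=-1/b
\]
define a positive definite form, which is invariant by \eqref{star}. We now compute $b$.

Identify the Cartan subalgebra $\h$ with its dual, and choose root vectors with $(x_\alpha^+,x_\alpha^-)=1$. By Step 1.2 of the proof of \cite[Theorem 2.6]{GRW}, for $h,h'\in\h$ we have
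\begin{equation}\label{JJ}
[J(h),J(h')]=[\tilde v(h'),\tilde v(h)],\qquad\text{where}\quad \tilde v(h)=\tfrac14\sum_{\alpha>0}(\alpha,h)(x_\alpha^+x_\alpha^-+x_\alpha^-x_\alpha^+).
\end{equation}
On the subspace $\h\subset V$, we have $\tilde v(h)h''=\hf\sum_{\alpha>0}(\alpha,h)(\alpha,h'')\,\alpha$.

Let $\xi_1,\dots,\xi_8$ be an orthonormal basis of $\h$. Apply \eqref{JJ} with $h=\xi_k$ and $h'=\xi_l$ to the vector $\xi_l$, pair the result with $\xi_k$, and sum over $k$ and $l$. The left-hand side gives $(64-8)b$. Let $\rho$ be half the sum of the positive roots. Since $\sum_l\tilde v(\xi_l)\xi_l=2\rho$, the right-hand side gives
\[
\tfrac14\sum_{\alpha,\beta>0}(\alpha,\beta)^3-(2\rho,2\rho).
\]
For positive roots, $(\alpha,\beta)^3=(\alpha,\beta)+6\delta_{\alpha\beta}$. There are $120$ positive roots, and $(\rho,\rho)=620$. Hence $56b=800-2480$, and $b=-30$.

\medskip
\noindent\textit{Step 2}: The quantum loop algebra.

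Take $V$ to be Hermitian, with the form normalized on the highest weight vector. The form is positive definite on the $U_q(\g)$-submodule generated by that vector, which contains all the non-zero weight spaces. It remains to consider the zero weight space, which has dimension $9$.

For $i\in\hat I$, let $u_i$ be a unit vector of weight $\alpha_i$, and set $y_i=f_iu_i$. By \eqref{norms}, $\langle y_i,y_i\rangle=1+q^2$. If $i\ne j$ are not adjacent, then $e_iu_j=0$, and so $\langle y_i,y_j\rangle=0$. If they are adjacent, then \eqref{star} gives
\[
\langle y_i,y_j\rangle=q\,\langle e_ju_i,e_iu_j\rangle .
\]
Here $e_ju_i$ and $e_iu_j$ are unit vectors of weight $\alpha_i+\alpha_j$, so $|\langle y_i,y_j\rangle|=q$.

The adjacency matrix of the affine Dynkin diagram has spectral radius $2$. Hence the eigenvalues of the Gram matrix of the nine vectors $y_i$ are at least $1+q^2-2q>0$. These vectors therefore form a basis of the zero weight space, and the form is positive definite on it. \qed

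\end{document}
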